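\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\bR}{\mathbb R}
\newcommand{\sn}{\mathsf n}
\newcommand{\sM}{\mathsf M}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

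\title[ ]{The Gevrey threshold for conformal-mean curvature boundary data in General Relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial boundary value problem for the vacuum Einstein equations in which the conformal class and the mean curvature of a timelike boundary are prescribed. An and Anderson showed that its linearization is injective with dense range at a class of real-analytic metrics. We prove this at all vacuum metrics of Gevrey class $3$. The index $3$ is optimal: both conclusions fail at a flat metric belonging to every Gevrey class of index $s>3$, so that neither extends to smooth metrics. We also prove that the nonlinear problem is locally well-posed, with geometric uniqueness, in the Gevrey classes $1<s\le3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact $n$-manifold with boundary $\Sigma$, $n\ge2$, and put $M=[0,1]\times S$ and $\cC=[0,1]\times\Sigma$. We consider Lorentz metrics $g$ on $M$ for which the level sets of the first coordinate $t$ are spacelike and $\cC$ is timelike, and we identify $S$ with $\{t=0\}$. The initial boundary value problem (IBVP) studied here asks for a solution of $\Ric_g=0$ with prescribed
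\be\label{data}
\Phi(g)=\big((g_S,K_S),\ ([g_\cC],H),\ \alpha_g\big).
\ee
These are the Cauchy data on $S$, the conformal class and mean curvature of $\cC$, and the angle $\alpha_g=g(\nu_S,\nu)$ along $\Sigma$ between the future unit normal $\nu_S$ of $S$ and the outward unit normal $\nu$ of $\cC$.

In Riemannian signature these boundary conditions are elliptic \cite{A}, and it was conjectured in \cite{AA1} that they are well-posed in Lorentzian signature. However, the round cylinder in Minkowski space carries linearized modes of angular frequency $l$ that grow like $\exp(c\,l^{1/3}t)$ \cite{AGM,LSW}. Liu, Reall, Santos and Wiseman \cite{LRSW} deduced that linearized solutions do not depend continuously on their data in $C^\infty$. Such modes are absent for a de Sitter boundary in Minkowski space \cite{AAG}; see \cite{Ma} for a recent survey. These results concern symmetric backgrounds and leave open the general questions of existence and uniqueness.

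The main general result is due to An and Anderson \cite{AA}. Fix a torsion-free reference connection $\bar\nabla$, let $V_g^\mu=g^{\alpha\beta}(\bar\Gamma^\mu_{\alpha\beta}-\Gamma^\mu_{\alpha\beta})$ be the corresponding harmonic gauge field, and set
$$\Phi^H(g)=\big(\Ric_g+\delta^*V_g,\ (g_S,K_S,\nu_S,V_g|_S),\ ([g_\cC],H,V_g|_\cC),\ \alpha_g\big).$$
We linearize at vacuum metrics in the gauge $V_g=0$, as in \cite[\S\S5--6]{AA}. A tensor is said to \emph{vanish initially} if it vanishes to infinite order at $t=0$. A linearized datum vanishes initially if its bulk and boundary components do and its other components are zero. The target $T(\cT^H)$ of $D\Phi^H_g$ consists of the smooth data that are compatible to all orders at $\Sigma$, that is, that differ from some $D\Phi^H_g(h)$ by a datum vanishing initially. It carries the $C^\infty$ topology.

Theorem 1.1 of \cite{AA} states that $D\Phi^H_g$ is injective with dense range if $\|g\|_{C^m}\le K$ for all $m$, or more generally if these norms grow at most exponentially in $m$. Such metrics are real-analytic. The natural question is whether smoothness of $g$ suffices. We show that it does not, and we determine the exact threshold in the Gevrey scale. Fix an analytic structure on $S$, and let $\cG^s$ be the class of tensors satisfying $|\p^\alpha f|\le C^{|\alpha|+1}|\alpha|!^s$ in local charts, up to the boundary.

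\begin{theorem}\label{ThmI}
Let $g\in\cG^3$ be a vacuum metric on $M$. Then $D\Phi^H_g$ is injective on smooth tensors and has dense range in $T(\cT^H)$.

If $g\in\cG^s$ with $1<s<3$ and $\bar\nabla=\nabla^g$, then every $\cG^s$ datum that vanishes initially is the image of a $\cG^s$ tensor on $M$.
\end{theorem}

\begin{theorem}\label{ThmII}
Let $n\ge3$ and $S=[0,1]\times T^{n-1}$. There is a flat metric $g\in\bigcap_{s>3}\cG^s$ on $M$ at which $D\Phi^H_g$ is not injective and does not have dense range. The kernel contains a solution of $\Ric'_h=0$ that vanishes near $S$ and is not of the form $\delta^*X$ with $X|_\cC=0$.
\end{theorem}

By the last statement, the failure of uniqueness persists in the moduli space of vacuum metrics.

Up to the threshold the nonlinear problem can also be solved. We call data as in \eqref{data}, with boundary part $([\sigma],\ell)\in\cG^s$, \emph{$\cG^s$-compatible} if they admit a formal solution of class $\cG^s$. This is a metric $g_0\in\cG^s$ with the given initial and corner data such that $\Ric_{g_0}$, $[(g_0)_\cC]-[\sigma]$ and $H_{g_0}-\ell$ vanish initially. This condition expresses the constraint equations and the corner conditions. It is necessary for the existence of a $\cG^s$ solution, and it restricts $([\sigma],\ell)$ only through their Taylor series at $\Sigma$.

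\begin{theorem}\label{ThmIII}
Let $1<s\le3$. Any $\cG^s$-compatible data are induced by a vacuum metric $g\in\cG^s$ on $[0,T]\times S$, for some $T>0$. Two vacuum metrics of class $\cG^3$ with the same data \eqref{data} are isometric near $S$, by a diffeomorphism equal to the identity on $S\cup\cC$.

If a sequence of data and formal solutions is bounded in $\cG^s$ and converges in $C^\infty$ to the given ones, then the solutions constructed exist on a common time interval and converge in $C^\infty$.
\end{theorem}

To our knowledge this is the first general existence theorem for the nonlinear IBVP with these boundary conditions. Theorem \ref{ThmII} concerns the linearized equations; we do not decide whether nonlinear uniqueness fails in $C^\infty$.

\medskip

Two ideas are taken from \cite{AA}. The first is the reduction of the boundary conditions to a Dirichlet condition, a wave equation along $\cC$ and two Neumann conditions. The second is the derivation of uniqueness from existence by self-adjointness. Our contribution to the positive results is a sharp bound for the loss in the resulting iteration: at frequency $\Lambda$ and with time weight $e^{-\gamma t}$, one cycle costs a factor $(\Lambda/\gamma^3)^{1/2}$. The bound rests on a weighted form of Tataru's trace estimate \cite{T}, for which we give an elementary proof. Absorbing a loss of derivatives by Gevrey regularity goes back to Leray and Ohya \cite{LO}.

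Theorem \ref{ThmII} follows the pattern of the classical counterexamples to uniqueness for weakly hyperbolic equations \cite{Le,CJS}, in which infinitely many episodes of growth accumulate at one time. Here the coefficients cannot be chosen freely, and we vary only the shape of a boundary in Minkowski space. Each episode is a small bump which converts a slowly varying wave to high frequency, amplifies it by the instability of \cite{AGM,LSW,LRSW}, and converts part of it back. The bumps are timelike separated, so the remaining high frequency radiation misses all later bumps.

Background material is collected in \S2. In \S3 we solve a model system, and in \S4 we deduce Theorems \ref{ThmI} and \ref{ThmIII}. A single bump is constructed in \S5, and Theorem \ref{ThmII} is proved in \S6.

\section{Background Material}

For $s>1$ the class $\cG^s$ contains cutoff functions, is dense in $C^\infty$, admits extension across a boundary, and is preserved by products, composition, inversion of maps and solution of ordinary differential equations. We use these standard facts freely.

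\subsection{Gauge and Green's identity}

Write $\bar h=h-\frac12(\tr h)g$ and let $\beta h=\delta\bar h$ be the Bianchi operator, so that $\beta\delta^*=-\frac12(\Box+\Ric)$. Let $g$ be vacuum with $V_g=0$, and put
$$\mathsf Lh=\Ric'_h+\delta^*V'_h,\qquad \mathsf b'_h=([g_\cC],H)'_h .$$
The Bianchi identity gives $\beta\delta^*V'_h=\beta\mathsf Lh$. The initial components of $D\Phi^H_g(h)$ determine $h$ and $\p_th$ on $S$ \cite[Lemma 3.1]{AA}. Together with $\mathsf Lh$ they therefore determine all derivatives of $h$ on $S$, continuously. In particular, an element of the kernel vanishes initially and satisfies $V'_h=0$ and $\Ric'_h=0$.

Adding $\delta^*X$ to $h$, with $X|_\cC=0$, changes neither $\Ric'_h$ nor the variations of the two fundamental forms of $\cC$. Moreover $X\mapsto V'_{\delta^*X}$ is a wave operator. By solving its Dirichlet problem we can give $V'_h$ any value that vanishes initially, and there is exactly one such $X$ vanishing initially. It follows that injectivity and density of the range do not depend on the choice of smooth $\bar\nabla$ with $V_g=0$. In linear questions we take $\bar\nabla=\nabla^g$, so that $V'_h=\beta h$.

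The following lemma is the duality argument of \cite[\S5]{AA}.

\begin{lemma}\label{dual}
On a slab $t_0\le t\le t_1$, let $k$ be a smooth solution of $\Ric'_k=0$, $\beta k=0$, $\mathsf b'_k=0$ that vanishes to infinite order on one end. Suppose that, in $C^\infty$, $\mathsf Lh_i\to F$, $\mathsf b'_{h_i}\to0$ and $\beta h_i|_\cC\to0$, and that all derivatives of $h_i$ tend to zero on the other end. Then $\int\la F,\bar k\ra=0$.
\end{lemma}

\begin{proof}
Up to terms on the ends, the first variation of $\int R_g+\frac2n\int_\cC H$ is $-\int\la\Ric_g,\bar h\ra$ plus an integral over $\cC$ that is linear in $\mathsf b'_h$. By the symmetry of the second variation, $\int\la\Ric'_h,\bar k\ra-\la\Ric'_k,\bar h\ra$ is a sum of bilinear terms on the ends and of terms on $\cC$ containing a factor $\mathsf b'_h$ or $\mathsf b'_k$. Hence $\int\la\Ric'_{h_i},\bar k\ra\to0$. Since $\delta\bar k=0$, integration by parts gives $\int\la\delta^*\beta h_i,\bar k\ra\to0$ as well.
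\end{proof}

\subsection{Function spaces}\label{spaces}

Let $Q=\{(x,y):x\le0,\ 0\le t\le T\}$, where $y=(y^a)$ and $y^0=t$, and let $\Gamma=Q\cap\{x=0\}$. For $1<s\le3$, $L,m\ge1$ and $0<\lambda\le1/T$, put
$$\gamma_k=\lambda(k+m),\qquad \Lambda_k=L(k+1)(k+m)^{s-1},\qquad M_k=\Lambda_0\cdots\Lambda_{k-1},\quad M_0=1.$$
Since $\Lambda_k/(k+1)$ is increasing,
\be\label{binom}
\tbinom kiM_iM_{k-i}\le M_k .
\ee
With $Z=(\e\p_x,\p_y)$, where $\e\in(0,1]$ is fixed in Proposition \ref{model}, define on $Q$ or $\Gamma$
$$\|c\|_{L,p}=\sum_{k\ge0}\frac{(1+k)^p}{M_k}\max_{|\alpha|=k}\,\sup e^{-\lambda kt}|Z^\alpha c| .$$
For $p\ge0$ this is a Banach algebra norm, by \eqref{binom}. We have $M_k\ge L^kk!^s$, with equality if $m=1$. So if $c$ satisfies uniform $\cG^s$ bounds, then $\|c\|_{L,p}\to\sup|c|$ as $L\to\infty$, uniformly in $m,\lambda,\e$.

\subsection{Scalar wave equations}

Let $g$ be a Lorentz metric on $Q$, conformally normalized by $g^{xx}=1$, and set
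$$P=g^{\mu\nu}\p_\mu\p_\nu,\qquad \sn=g^{x\mu}\p_\mu,\qquad P_\Gamma=q^{ab}\p_a\p_b,\qquad q^{ab}=g^{ab}-g^{xa}g^{xb}.$$
Assume, for some $K\ge1$ and $0<a\le1$, that
\be\label{Hg}
g^{tt},\,g_{tt}\le-K^{-1},\qquad |g_{\mu\nu}|,\ \|g^{\mu\nu}\|_{L,p}\le K,\qquad \|\p^\alpha g^{\mu\nu}\|_{L,p}\le Ka\quad(1\le|\alpha|\le3).
\ee
The parameter $a$ will be small in \S5 and equal to $1$ elsewhere. In \S\S2--3, the constants in $\lesssim$ depend only on $K$ and the dimensions, and the functions $v$ are smooth, have compact support and vanish initially.

For smooth data vanishing initially, the Dirichlet problem for $P$, the Neumann problem for $(P,\sn)$ and the Cauchy problem for $P_\Gamma$ have unique smooth solutions vanishing initially. These are supported in the causal future of the data \cite{Ik}, \cite[\S24.1]{H}.

Let $\|v\|_\gamma$ and $|v|_\gamma$ be the $L^2$ norms of $e^{-\gamma t}v$ on $Q$ and $\Gamma$, and let
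$$\|v\|_{\gamma,*}=\|v\|_\gamma+\gamma^{-1/2}\sup_te^{-\gamma t}\|v(t)\|_{L^2}.$$
Then $\gamma\|v\|_{\gamma,*}\lesssim\|\p_tv\|_\gamma$ and $\gamma|v|_\gamma\le|\p_tv|_\gamma$. When $\gamma/a$ is large one has
\begin{align}
\gamma|\p_yv|_\gamma&\lesssim|P_\Gamma v|_\gamma,\label{E1}\\
\gamma\|\p v\|_{\gamma,*}+\gamma^{1/2}|\p v|_\gamma&\lesssim\|Pv\|_\gamma+\gamma^{1/2}|\p_yv|_\gamma,\label{E2}\\
\gamma\|\p v\|_{\gamma,*}^2&\lesssim(\|Pv\|_\gamma+\|\p\Psi\|_\gamma)\|\p v\|_{\gamma,*}+|\sn v-\Psi|_\gamma\,|\p_yv|_\gamma,\label{E3}
\end{align}
where $\Psi$ is any function on $Q$ of the same kind as $v$. The first two are the usual energy estimates for the Cauchy and Dirichlet problems. For the third use the multiplier $\p_t$, whose flux through $\Gamma$ is $\sn v\,\p_tv$. Write $\int_\Gamma e^{-2\gamma t}\Psi\p_tv=\int_Qe^{-2\gamma t}\p_x(\Psi\p_tv)$, and integrate the term $\Psi\p_t\p_xv$ by parts in $t$.

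\section{A Model System}

The unknown in this section is a vector $w=(w_0,w_1,w_2,w_3)$ whose components are divided into four groups, some of which may be empty. The system is
\be\label{sys}
\begin{aligned}
Pw&=c\,\p w+c\,w+F&&\text{in }Q,\\
w_0&=f_0&&\text{on }\Gamma,\\
P_\Gamma w_1&=c\,\p w+c\,w+b\,\p_y^2w_0+f_1&&\text{on }\Gamma,\\
\sn w_2&=c\,w+f_2&&\text{on }\Gamma,\\
\sn w_3&=b\,\p_y(w_0,w_1,w_2)+c\,w+f_3&&\text{on }\Gamma.
\end{aligned}
\ee
The letters $b$ and $c$ stand for various matrix coefficients with
\be\label{Hc}
\|b\|_{L,p}\le K,\qquad\|\p^\alpha c\|_{L,p}\le Ka\quad(|\alpha|\le2).
\ee

\begin{proposition}\label{model}
There is $p$, depending only on the dimension, and for each $K$ there are $\e,C>0$, with the following property. Assume \eqref{Hg}, \eqref{Hc}, $T\le K$, $\lambda T\le1$ and
\be\label{cond}
a\le\e\lambda,\qquad1\le\gamma_k\le\Lambda_k,\qquad a^2\Lambda_k\le\e\gamma_k^3\qquad(k\ge0).
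\ee
Let $D=(F,f_0,\dots,f_3)$ vanish initially, be supported in a ball of radius $K$, and satisfy $\|D\|_{L,p}<\infty$. Then \eqref{sys} has a solution that vanishes initially, is supported in the causal future of $\supp D$, and satisfies
\be\label{main}
\|w\|_{L,-p}\le C(Lm)^pe^{\lambda mT}\|D\|_{L,p}.
\ee
If $D=0$, every compactly supported solution that vanishes initially and has $\|w\|_{L,p}<\infty$ is zero.
\end{proposition}

The last inequality in \eqref{cond} is the source of the restriction $s\le3$.

\subsection{The trace estimate}

\begin{lemma}\label{trace}
For $\mu\ge\gamma\ge1$,
$$|v|_\gamma\lesssim\mu^{1/2}\|v\|_{\gamma,*}+\mu^{-1}|\sn v|_\gamma+\mu^{-3/2}\big(\|Pv\|_\gamma+\gamma\|\p v\|_{\gamma,*}+a\mu^{-1}\|\p_y^2v\|_\gamma\big).$$
\end{lemma}

\begin{proof}
Put $\mathsf X=\|v\|_{\gamma,*}$ and let $\mathsf Y$ be the expression in parentheses. Extend $v$ by zero to $t<0$, and extend $g^{\mu\nu}$ there with comparable bounds on three derivatives. Let $V(r,y)$ be the value of $v$ at time $r$ along the flow of $-\sn$ starting from $(0,y)$. It is defined for $0\le r\le2/\mu$ and $t\le T-2K/\mu$, and $e^{-\gamma t}$ changes by a bounded factor along these flow lines. The flow maps $\Gamma$ to $\{x=-r\}$. Its tangential Jacobian is $I+O(ar)$ and its second derivatives are $O(ar)$. Since $P=\sn^2+q^{ab}\p_a\p_b+O(a)\p$, we obtain
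$$\p_r^2V+\p_a\big(q^{ab}(0,y)\p_bV\big)=\tilde F,\qquad|\tilde F|\lesssim|Pv|+a|\p v|+a\mu^{-1}|\p_y^2v| .$$

Let $\chi(t)$ be piecewise linear, equal to $1$ for $t\le T-3K/\mu$ and to $0$ for $t\ge T-2K/\mu$. Put $\varpi=\chi e^{-2\gamma t}$ and
$$\Xi(r,r')=\int\varpi\,V(r,y)V(r',y)\,dy .$$
In $(\p_r^2-\p_{r'}^2)\Xi$ the tangential operators cancel after integration by parts, except where a derivative falls on $\varpi$. By the definition of the starred norm, $\iint|\varpi'|V^2\,dy\,dr\lesssim\gamma\mathsf X^2$ and $\iint|\varpi'||\p_yV|^2\,dy\,dr\lesssim\gamma\|\p v\|^2_{\gamma,*}$. Hence by Cauchy--Schwarz
$$\iint_{[0,2/\mu]^2}|(\p_r^2-\p_{r'}^2)\Xi|\,dr\,dr'\lesssim\mu^{-1}\mathsf X\mathsf Y .$$
D'Alembert's formula on the triangle $\Delta$ with vertices $(0,0)$, $(2\rho,0)$, $(\rho,\rho)$ reads
$$\Xi(0,0)=2\Xi(\rho,\rho)-\Xi(2\rho,0)-\int_0^{2\rho}\p_{r'}\Xi(r,0)\,dr+\iint_\Delta(\p_r^2-\p_{r'}^2)\Xi .$$
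Averaging over $0\le\rho\le1/\mu$ gives
$$\Xi(0,0)\lesssim\mu\mathsf X^2+\mu^{1/2}\mathsf X\,\Xi(0,0)^{1/2}+\mu^{-1/2}\mathsf X|\sn v|_\gamma+\mu^{-1}\mathsf X\mathsf Y .$$
This bounds the part of $|v|^2_\gamma$ with $t\le T-3K/\mu$. On each remaining time slice, $\int v^2|_{x=0}\le2\|v(t)\|_{L^2}\|\p_xv(t)\|_{L^2}$. So the remaining part is $\lesssim\mu^{-1}\gamma\,\mathsf X\|\p v\|_{\gamma,*}\le\mu^{-1}\mathsf X\mathsf Y$.
\end{proof}

\subsection{Linear estimates}

Assume \eqref{cond} and put $\mu_k=(\gamma_k\Lambda_k)^{1/2}$, so that $\gamma_k\le\mu_k\le\Lambda_k$. For a positive sequence $\omega$ write
$$\|\omega v\|=\sum_k\frac{\omega_k}{M_k}\max_{|\alpha|=k}\|\p_y^\alpha v\|_{\gamma_k},$$
and define $\|\omega v\|_*$ and $|\omega v|$ in the same way. In these expressions $\gamma$ and $\mu$ denote the sequences $(\gamma_k)$ and $(\mu_k)$. Set
$$[\omega v]=\|\omega\,\p v\|_*+|\omega\mu^{-1/2}\p v| .$$
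Every weight used below satisfies $\omega_k/\omega_l\le(1+|k-l|)^{20}$, and we take $p\ge20$. By \eqref{binom}, multiplication by $c$ then has norm at most $\|c\|_{L,p}$. Since $\lambda T\le1$, the norms with exponents $\gamma_k$ and $\gamma_{k+1}$ are comparable.

\begin{lemma}\label{scalar}
If $\e$ is small, then for $\omega\in\{1,\gamma,\mu^{-1/2}\}$,
\begin{align}
|\omega\gamma\,\p_yv|&\lesssim|\omega P_\Gamma v|,\label{S1}\\
[\omega v]&\lesssim\|\omega\gamma^{-1}Pv\|+|\omega\gamma^{-1/2}\p_yv|,\label{S2}\\
[\omega v]&\lesssim\|\omega\gamma^{-1}Pv\|+|\omega\gamma^{-1}\mu^{1/2}\sn v| .\label{S3}
\end{align}
\end{lemma}

\begin{proof}
With maxima taken over $|\alpha|=k$, put
$$e_k=\frac{\max\|\p\p_y^\alpha v\|_{\gamma_k,*}}{M_k},\qquad\tau_k=\frac{\max|\p_y\p_y^\alpha v|_{\gamma_k}}{\mu_k^{1/2}M_k},\qquad\theta_k=\frac{\max\sup e^{-\lambda kt}|\p_y^\alpha\p g^{-1}|}{M_k}.$$
Because $g^{xx}=1$, every term of $P$ with a variable coefficient contains a tangential derivative. Leibniz' rule, \eqref{binom}, and the inequalities $\binom k{i+1}\le k\binom{k-1}i\le k\binom ki$ and $k\le\gamma_k/\lambda$ give, for $|\alpha|=k$,
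\be\label{comm}
\frac{\|[P,\p_y^\alpha]v\|_{\gamma_k}+\|\p[\sn,\p_y^\alpha]v\|_{\gamma_k}}{\gamma_kM_k}\lesssim\frac{(\theta*e)_k}\lambda,\qquad
\frac{\mu_k^{1/2}|[\sn,\p_y^\alpha]v|_{\gamma_k}}{\gamma_kM_k}\lesssim\frac{\mu_k}{\Lambda_k}\,\frac{(\theta*\tau)_{k-1}}\lambda .
\ee
Convolution with $\theta/\lambda$ has norm $\lesssim a/\lambda\le\e$ on $\ell^1(\omega)$, and its $k$-th entry involves only indices $\le k$. Apply \eqref{E2} to $\p_y^\alpha v$, sum over $k\le k_1$, absorb the commutators and let $k_1\to\infty$. This proves \eqref{S2}. In the same way \eqref{E1} gives \eqref{S1}.

For \eqref{S3}, assume that the right side $\mathsf R$ is finite and put
$$d_k=(\gamma_kM_k)^{-1}\max\big(\|P\p_y^\alpha v\|_{\gamma_k}+\mu_k^{1/2}|\sn\p_y^\alpha v|_{\gamma_k}\big).$$
Apply \eqref{E3} with $\Psi=0$ to $\p_y^\alpha v$, and Lemma \ref{trace} with $(\gamma_k,\mu_k)$ to $\p_y\p_y^\alpha v$. Since $\gamma_k\Lambda_k=\mu_k^2$ and, by \eqref{cond}, $a\Lambda_k^2\le\mu_k^3$, we get
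$$e_k^2\lesssim d_k(e_k+\tau_k),\qquad\tau_k\lesssim e_k+e_{k+1}+e_{k+2}+d_{k+1}.$$
By Young's inequality and \eqref{comm},
$$\textstyle\sum\omega_k(e_k+\tau_k)\lesssim\sum\omega_kd_k\lesssim\mathsf R+\e\sum\omega_k(e_k+\tau_k),$$
provided that the sum on the left is finite.

To remove this proviso, apply \eqref{E3} to $\p_y^\alpha v$ with $\Psi=\chi(x)\p_y^\alpha(\sn v|_\Gamma)+[\sn,\p_y^\alpha]v$, where $\chi$ is a cutoff with $\chi(0)=1$. The boundary term disappears, and the argument for \eqref{S2} gives $\sum(1+k)^{-3}\omega_ke_k<\infty$. The ordinary trace inequality gives $\tau_k\lesssim e_k+\Lambda_ke_{k+1}$. So the proviso holds for the weights $\omega_k(1+\delta k)^{-6}$, and we let $\delta\to0$. Finally, $\p_xv=\sn v-g^{xa}\p_av$ controls the normal derivative on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Tangential derivatives of $w_0$ are known on $\Gamma$, so the terms $b\,\p_y^2w_0$ and $b\,\p_yw_0$ can be moved into the data. Let $c_*(y)$ be the matrix whose rows are the coefficients $c$ of the last two equations in \eqref{sys}, with zero rows for $w_0$ and $w_1$. The substitution $w\mapsto\exp(-c_*\sin x)w$ removes the terms $cw$ from these two equations. It preserves the form of the others, with new coefficients satisfying $\|c\|_{L,p}\lesssim a$.

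Given $w$, insert it in the remaining terms with a coefficient $c$, and define $\tilde w$ by solving scalar problems in the following order: the wave equation on $\Gamma$ for $\tilde w_1|_\Gamma$; the Dirichlet problems for $\tilde w_0,\tilde w_1$; the Neumann problem for $\tilde w_2$; and the Neumann problem for $\tilde w_3$, with datum $b\,\p_y(\tilde w_1,\tilde w_2)+f_3$.

Suppose that $D=0$ and $[w]\le1$. Then $\|P\tilde w\|\lesssim a$ and $|\mu^{-1/2}P_\Gamma\tilde w_1|\lesssim a$. By \eqref{S1} with $\omega=\mu^{-1/2}$ and \eqref{S3} with $\omega=\gamma$,
$$|\gamma\mu^{-1/2}\p_y(\tilde w_1,\tilde w_2)|\lesssim a .$$
Now \eqref{S2} and \eqref{S3} with $\omega=1$ give
$$[\tilde w]\lesssim a\sup_k\big(\gamma_k^{-1}+\mu_k^{1/2}\gamma_k^{-3/2}+\mu_k\gamma_k^{-2}\big)\lesssim\sup_k\big(a^2\Lambda_k/\gamma_k^3\big)^{1/2}\le\e^{1/2}.$$
So the affine map $w\mapsto\tilde w$ is a contraction for small $\e$, which proves uniqueness. Iteration from $w=0$ gives a solution with the stated support, and $[w]\lesssim(Lm^2)^2\|D\|_{L,6}$ because $\Lambda_k\le Lm^2(1+k)^3$. The solution is smooth, since the equation expresses $\p_x^2w$ by derivatives of lower normal order.

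It remains to estimate normal derivatives, for which we return to the original unknown. Let $n_k=M_k^{-1}\max_{|\alpha|=k}\|Z^\alpha w\|_{\gamma_k}$. Derivatives containing $\p_x$ at most once are controlled by $[w]$. For the others use
$$Z_x^2w=-2\e g^{xa}Z_xZ_aw-\e^2g^{ab}Z_aZ_bw+\e^2(c\,\p w+c\,w+F).$$
By \eqref{binom}, $\sum_{k\le k_1}n_k\lesssim[w]+\|F\|_{L,0}+\e\sum_{k\le k_1}n_k$, which bounds $\sum n_k$. Apply the Sobolev inequality on $\{x\le0,\ t\le T\}$ to $e^{-\gamma_kt}Z^\alpha w$, extended by zero to $t<0$. This costs a fixed power of $\Lambda_k$ and gives \eqref{main} for $p$ large.
\end{proof}

\begin{remark}\label{par}
Suppose that the coefficients satisfy uniform $\cG^s$ bounds. Then \eqref{Hg} and \eqref{Hc} hold with $a=1$ and a fixed $K$ for all large $L$, and \eqref{cond} can be arranged in two ways.

(i) For $s\le3$, take $m=1$, $L$ large and $\lambda=(2L/\e)^{1/3}$. Then \eqref{cond} holds with any $L'\in[L,2L]$ in place of $L$.

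(ii) For $s<3$, take $\lambda=1/\e$ and $L=\lambda m^r$, where $\max(0,2-s)<r<3-s$ and $m$ is large. Here $L$ is arbitrarily large, while the time $1/\lambda$ is fixed.

In particular, \emph{local uniqueness} holds: if the coefficients are $\cG^3$, a $\cG^3$ solution of the homogeneous system that is defined near a point of $\{t=0\}$ and vanishes initially is zero near that point. Indeed, its product with a cutoff solves \eqref{sys} with data supported away from the point, and so coincides with the solution given by Proposition \ref{model}. Interior points are covered by introducing an artificial Dirichlet boundary.
\end{remark}

\subsection{The nonlinear system}

Consider now
\be\label{nsys}
\begin{gathered}
Pw=R(w,\p w),\qquad w_0=R_0,\qquad P_\Gamma w_1=R_1(w,\p w,\p_y^2w_0),\\
\sn w_2=R_2(w),\qquad\sn w_3=R_3\big(w,\p_y(w_0,w_1,w_2)\big),
\end{gathered}
\ee
where $g=g(w)$, and all functions also depend on the point and are $\cG^s$ in all their arguments. The linearization at any $w$ has the form \eqref{sys}, and so does the system satisfied by the difference of two solutions.

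\begin{proposition}\label{newton}
Let $1<s\le3$. Suppose that $w^0\in\cG^s$ solves \eqref{nsys} near a point of $\{t=0\}$, up to errors that vanish initially. Then near that point there is a solution $w\in\cG^s$ such that $w-w^0$ vanishes initially. Its germ is unique in $\cG^3$.
\end{proposition}

\begin{proof}
Uniqueness follows from Remark \ref{par}. For existence we use Newton's method in a scale of spaces, as in \cite{Mo}. Write the system as $\mathcal F(z)=0$ with $z=w-w^0$. Modify it away from the point so that it is defined on $Q$ with uniform bounds and $\mathcal F(0)$ has compact support. Take $m=1$. For any $\cG^s$ function $R$, Fa\`a di Bruno's formula and the inequality $i!\,r!\,l_1!\cdots l_r!\le(i+l_1+\dots+l_r)!$, valid for $l_j\ge1$, give
$$\|R(\cdot,z)\|_{L,p}\le\sup|R|+C\sum_{i+r\ge1}(C/L)^i\,(C\|z\|_{L,p})^r .$$
Hence, for $L$ large, the linearization at $z$ satisfies \eqref{Hg} and \eqref{Hc} with $a=1$ and a fixed $K$, as long as $\sum_{|\alpha|\le4}\|\p^\alpha z\|_{L,p}$ is small. The Taylor remainder of $\mathcal F$ is quadratic in the same norms.

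Choose $L,\lambda$ as in Remark \ref{par}(i) and put $L_j=(2-2^{-j})L$. Then $\|\p^\alpha c\|_{L_{j+1},p}\le C^{j+1}\|c\|_{L_j,-p}$ for $|\alpha|\le4$. Starting from $z_0=0$, solve $D\mathcal F(z_j)(z_{j+1}-z_j)=-\mathcal F(z_j)$ by Proposition \ref{model} with parameter $L_j$. The supports stay in a fixed cone. With $\epsilon_j=\|\mathcal F(z_j)\|_{L_j,p}$ we get
$$\sum_{|\alpha|\le4}\|\p^\alpha(z_{j+1}-z_j)\|_{L_{j+1},p}\le C^{j+1}\epsilon_j,\qquad\epsilon_{j+1}\le C^{j+1}\epsilon_j^2,$$
with $C$ independent of $T\le1/\lambda$. As $\mathcal F(0)$ vanishes initially, $\epsilon_0=O(T)$. For small $T$, therefore, $\epsilon_j\le(C^2\epsilon_0)^{2^j}$, the smallness condition persists, and $z_j$ converges in $\|\cdot\|_{2L,p}$ to a solution.
\end{proof}

\section{Existence and Uniqueness}

\subsection{Boundary equations}\label{bdry}

Let $E_g=\overline{\Ric_g}$ be the Einstein tensor, and let $V^\top$ be the part of $V=V_g$ tangent to $\cC$. Following \cite[\S3]{AA}, we replace the boundary data $([g_\cC],H,V)$ by
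\be\label{newb}
[g_\cC],\qquad E_g(\nu,\nu),\qquad H-g(V,\nu),\qquad V^\top .
\ee
Near a point of $\cC$ choose coordinates with $\cC=\{x=0\}$ and $\p_t$ timelike, and write
$$g=N^2dx^2+q_{ab}(dy^a+Y^adx)(dy^b+Y^bdx),\qquad q=e^{2w_1}\hat q,\qquad\hat q_{tt}=-1 .$$
Let $w_0$ consist of the other components of $\hat q$, and put $w_2=N$ and $w_3=(Y^a)$. We use the operators $P,\sn,P_\Gamma$ of the metric $N^{-2}g$, so that $\sn=N\nu$.

The principal part of $\Ric_g+\delta^*V$ is $-\frac12g^{\alpha\beta}\p_\alpha\p_\beta g_{\mu\nu}$, and prescribing $[g_\cC]$ prescribes $w_0$. If $A$ is the second fundamental form of $\cC$, the Gauss equation gives
$$-2E_g(\nu,\nu)=R_q+|A|^2-H^2=-2(n-1)N^{-2}P_\Gamma w_1+(\text{a function of }w,\p w,\p_y^2w_0).$$
The identity $\Box_gf=\nu\nu f+H\nu f+\Box_qf+\la d\log N,df\ra_q$, applied to $x$ and $y^a$, gives
$$H-g(V,\nu)\equiv N^{-2}\sn N,\qquad(V^\top)^a\equiv-N^{-2}\sn Y^a+\Box_qy^a+q^{ab}\p_b\log N,$$
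modulo terms that are linear in $\bar\Gamma$ and contain no derivative of $g$.

Thus prescribing $\Ric_g+\delta^*V$ and \eqref{newb} is a system of the form \eqref{nsys}, and its linearization has the form \eqref{sys}. The coefficients $b$ depend only on $g$. The coefficients $c$ are analytic functions of $(g,\p g,\p^2g,\bar\Gamma,\p\bar\Gamma)$ that vanish when all arguments but the first are zero. The next lemma recovers the original boundary conditions.

\begin{lemma}\label{gauge}
Let $g$ and a vector field $W$ be of class $\cG^3$. Suppose that $W$ vanishes initially, that $\beta\delta^*W=0$, and that $W^\top=0$ and $\overline{\delta^*W}(\nu,\nu)=0$ on $\cC$. Then $W=0$.
\end{lemma}

\begin{proof}
When $W^\top=0$, we have $2\,\overline{\delta^*W}(\nu,\nu)=g(\nabla_\nu W,\nu)-Hg(W,\nu)$. So $W$ solves a homogeneous system \eqref{sys} with $w_0=W^\top$ and $w_2=g(W,\nu)$. Apply local uniqueness at the last time up to which $W$ vanishes.
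\end{proof}

\subsection{The linearized problem}\label{linsol}

\begin{proof}[Proof of Theorem \ref{ThmI}]
Consider Gevrey data $F$ on $M$ and $(\sigma',\ell',V'_\cC)$ on $\cC$ that vanish for $t\le t_0$. By linearity and finite propagation speed, we may assume they are supported in a small part of a chart. Using Proposition \ref{model}, first solve $\beta\delta^*W=\beta F$ with $W|_\cC=V'_\cC$. Then solve $\mathsf Lh=F$, with the linearization of \eqref{newb} equal to
$$\sigma',\qquad\overline{(F-\delta^*W)}(\nu,\nu),\qquad\ell'-g(W,\nu),\qquad W^\top .$$
Lemma \ref{gauge} applies to $\beta h-W$. Hence $\beta h=W$ and $H'_h=\ell'$, so $h$ has the required data.

The solution exists on $[t_0,t_0+T_0]$, with $T_0>0$ depending only on $g$, in each of the following cases.
\begin{itemize}
\item[(i)] $g\in\cG^3$ and the data are $\cG^2$. Such data have finite norm for $s=3$ and every $L$, so $L$ in Remark \ref{par}(i) depends only on $g$.
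\item[(ii)] $g$ and the data are $\cG^s$ with $s<3$, by Remark \ref{par}(ii).
\end{itemize}
In case (ii), multiply $h$ by a $\cG^s$ cutoff in $t$ and subtract the data of the product. What remains vanishes for $t\le t_0+T_0/2$. Finitely many repetitions prove the last statement of the theorem.

Next we show, by downward induction on $t_0$ in steps of $T_0$, that smooth data vanishing for $t\le t_0$ lie in the closure of the range. It suffices to treat $\cG^2$ data vanishing for $t\le t_0$, since these are dense among them. Solve by (i) and extend the solution smoothly to $M$. The remaining error is smooth and vanishes for $t\le t_0+T_0$, so it is covered by the induction hypothesis. The case $t_0=0$ shows that the range is dense.

Finally, let $k$ be a smooth element of the kernel that vanishes for $t\le t_0$, and let $t_1=\min(t_0+T_0,1)$. Let $F\in\cG^2$ have compact support in the interior of the slab $t_0\le t\le t_1$. By (i) with time reversed, $\mathsf Lh=F$ has a solution on the slab that has zero boundary data and vanishes near $t=t_1$. Lemma \ref{dual} gives $\int\la F,\bar k\ra=0$. So $k=0$ on the slab, and by repetition on $M$.
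\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Theorem \ref{ThmIII}]
Take $\bar\nabla=\nabla^{g_0}$ and consider the system
\be\label{red}
\Ric_g+\delta^*V=0;\qquad[g_\cC]=[\sigma],\quad E_g(\nu,\nu)=0,\quad H-g(V,\nu)=\ell,\quad V^\top=0 .
\ee
The metric $g_0$ solves it up to errors that vanish initially. Proposition \ref{newton} gives a solution near each point of $S$. By uniqueness of germs and compactness, these combine to a solution $g\in\cG^s$ on some $[0,T]\times S$. By the Bianchi identity and Lemma \ref{gauge}, $V=0$. Hence $\Ric_g=0$ and $H=\ell$.

For a sequence as in the theorem, all constants in this construction are uniform. So the solutions exist on a common interval and are bounded in $\cG^s$. Every subsequential limit solves the limiting system \eqref{red}, and local uniqueness gives convergence.

Now let $g,\tilde g\in\cG^3$ be vacuum metrics with the same data. Extend both to $\cG^3$ metrics on a larger manifold. In Gaussian coordinates based on $S$, the vacuum equations and the Cauchy data determine the Taylor series of the metric at $S$. So the normal exponential maps give a $\cG^3$ local diffeomorphism $\varphi$, fixing $S$, such that $\varphi^*\tilde g-g$ vanishes to infinite order on $S$.

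We claim that the inclusion $\iota$ of $\cC$ and the embedding $\tilde\iota=\varphi^{-1}\circ\iota$ agree to infinite order at $\Sigma$. They agree on $\Sigma$, and they have the same tangent planes there because the corner angles agree. Their differentials then differ by a conformal map of $T\cC$ that fixes $T\Sigma\ne0$ and the time orientation, and such a map is the identity. Suppose that $\tilde\iota-\iota=t^kX+O(t^{k+1})$ in coordinates, with $k\ge2$. The induced metrics differ by
$$kt^{k-1}(dt\otimes X^\top+X^\top\otimes dt)+O(t^k).$$
The leading coefficient is a multiple of $g_\cC$ and vanishes on $T\Sigma$, so $X^\top=0$. The mean curvatures then differ by $-k(k-1)t^{k-2}|dt|^2_{g_\cC}\,g(X,\nu)+O(t^{k-1})$, so $X=0$. The claim follows by induction.

We may therefore correct $\varphi$ in a collar of $\cC$, by a $\cG^3$ term vanishing to infinite order on $S$, so that it fixes $S\cup\cC$. Thus we may assume that $\tilde g-g$ vanishes initially. The identity $(M,\tilde g)\to(M,g)$ is then a wave map up to an error that vanishes initially. Proposition \ref{newton}, with Dirichlet conditions only, gives a wave map near $S$ that equals the identity on $\cC$ and to infinite order on $S$. It is a diffeomorphism near $S$. The push-forward of $\tilde g$ under this map and the metric $g$ both solve \eqref{red} with $\bar\nabla=\nabla^g$, and their difference vanishes initially. So they coincide near $S$.
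\end{proof}

\section{Amplification at the Boundary}

From now on $n\ge3$ and $\kappa=\frac{n-2}{n-1}\in(0,1)$.

\subsection{Reduction to three dimensions}

Let $\eta=-2\,du\,dv+dx^2$ on $\bR^{1,2}$, and put $y=(u,v)$ and $t=u+v$. For a function $\psi(y)$ that is small in $C^1$, consider the flat spacetime $\{x\le\psi\}\times\bR^{n-2}$ with metric $\eta+|dz|^2$. In this section $q,A,H,\nu$ refer to the surface $x=\psi$ in $\bR^{1,2}$. A prime with subscript $X$ denotes the variation under an $\bR^{1,2}$-valued displacement $X$ of this surface. For a pair $U=(\phi,X)$, with $\phi$ a function on $\{x\le\psi\}$, define
\be\label{Pdef}
\cP_\psi U=\big(\Box\phi,\ \ q'_X-2\phi q,\ \ H'_X-\kappa(\nu\phi-H\phi)\big)=(F,\sigma,\ell),\qquad B=A'_X .
\ee
Extend $X$ to a vector field and put
\be\label{hdef}
h=2\delta^*X-2\kappa\phi\,\eta+\tfrac2{n-1}\phi\,|dz|^2 .
\ee
The trace reversal of $h-2\delta^*X$ is $2\phi|dz|^2$, which is divergence free. So $\Ric'_h=0$ if and only if $\Box\phi=0$. Direct computation gives $(g_\cC)'_h=\sigma+\frac2{n-1}\phi\,g_\cC$ and $H'_h=\ell$. Thus $\cP_\psi U=0$ implies $\Ric'_h=0$ and $\mathsf b'_h=0$.

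Conversely, every solution of $\Ric'_h=0$ that is invariant under the Euclidean group of the variables $z$ has the form \eqref{hdef}. Its $zz$ components define $\phi$ and give $\Box\phi=0$. What remains is a linearized vacuum metric in dimension three, hence equal to some $2\delta^*X$. The Cartesian second derivatives of $X$ are linear combinations of first derivatives of $h$. So if $h$ vanishes in the past, $X$ is recovered on the boundary by two integrations in $t$.

We identify $\{x\le\psi\}$ with $\{x\le0\}$ by the map $(x,y)\mapsto(x+\chi_0(x)\psi(y),y)$, where $\chi_0\in\cG^2$ is a fixed cutoff supported in $|x|\le1$ with $\chi_0(0)=1$. Then $\cP_\psi=\cP_0$ outside $[-1,0]\times\supp\psi$.

Let $\pi=(A-Hq)^\sharp\,dv_q$. For $D=(F,\sigma,\ell)$ and $U^*=(\phi^*,X^*)$ define
$$\la D,U^*\ra=2\kappa\int_{x\le\psi}F\phi^*+\int_{x=\psi}\Big(\sigma\cdot\pi'_{X^*}+2\phi^*\big(\ell+\la\mathring A,\sigma\ra\big)\,dv_q\Big).$$
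On the boundary put $J=|\phi|+|\p_y\phi|+|\Box_q\phi|$. Here and below $|\cdot|$ is the Euclidean norm of the coordinate components.

\begin{lemma}\label{green}
{\rm(a)} If $\supp U\cap\supp U^*$ is compact, then $\la\cP_\psi U,U^*\ra=\la\cP_\psi U^*,U\ra$.

{\rm(b)} Let $\dot\cP$ be the derivative of $\cP_\psi$ in the direction of a compactly supported $\dot\psi$. If $\cP_\psi U=\cP_\psi U^*=0$ near $[-1,0]\times\supp\dot\psi$, then $\la\dot\cP U,U^*\ra=\int\dot\psi\,\cB(U,U^*)\,dy$. Here $\cB$ is a bilinear differential expression with
$$\cB(U,U^*)=\cB_0(B,B^*)+O(JJ^*+J|B^*|+|B|J^*),\qquad\cB_0(B,B^*)=2\la B,B^*\ra_q+\tfrac2{n-2}\tr B\,\tr B^* .$$
The form $\cB_0$ is nondegenerate.
\end{lemma}

\begin{proof}
(a) By the Codazzi equation, $\int\pi\cdot q'_X$ is the variation of $-2\int H\,dv_q$. Hence $\int\pi'_X\cdot q'_{X^*}$ is symmetric in $X$ and $X^*$. Varying $\pi\cdot q=-H\,dv_q$ gives $\pi'_X\cdot q=-(H'_X+\la\mathring A,\sigma\ra)dv_q$. Now substitute \eqref{Pdef} and use Green's formula for $\Box$.

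(b) By (a), $\la\dot\cP U,U^*\ra$ is unchanged if $U$ is also varied with compact support. Since $\cP_\psi U=0$, it is also unchanged by reparametrizations. So we may move the surface with normal speed $\xi$, where $\xi\,dv_q=\dot\psi\,dy$, keep $\phi$ fixed as a function on $\bR^{1,2}$, and take $\dot X=\xi\nu'_X$. We have
$$\dot q=2\xi A,\quad\dot H=-\Box_q\xi-\la A,A\ra\xi,\quad\dot\phi=\xi\,\nu\phi,\quad(\nu\phi)\dot{}=-\xi(\Box_q\phi+H\nu\phi)-\la d\xi,d\phi\ra .$$
Vary the first two identities along $X$, using $q'_X=2\phi q$ and $\kappa\,\nu\phi=\tr B+O(|\phi|)$. This gives
$$\dot\sigma=2\xi\big(B-\kappa^{-1}(\tr B)q+O(|\phi|)\big),\qquad\dot\ell=(2-\kappa)\phi\Box_q\xi+\kappa\big(\xi\Box_q\phi+\la d\xi,d\phi\ra\big)+\xi\,O(|B|+|\phi|).$$
Also $\pi'_{X^*}=(B^*-(\tr B^*)q+O(|\phi^*|))^\sharp dv_q$. Insert these in the pairing and integrate the derivatives off $\xi$. Since $\kappa^{-1}-1=\frac1{n-2}$, the formula follows. Splitting $B$ into its trace and trace-free parts shows that $\cB_0$ is nondegenerate.
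\end{proof}

\subsection{The plane boundary}

For $\psi=0$ write $X=Y+f\p_x$ with $Y$ tangential. Then $B=-\p_y^2f$, and \eqref{Pdef} becomes
\be\label{plane}
2\p_uY_u=\sigma_{uu},\quad2\p_vY_v=\sigma_{vv},\quad2\phi|_{x=0}=\sigma_{uv}-\p_uY_v-\p_vY_u,\quad\Box\phi=F,\quad2f_{uv}=\kappa\p_x\phi+\ell .
\ee
These equations can be solved in the order written. So compactly supported smooth data have unique retarded and advanced solutions, and on bounded sets these obey $C^k$ estimates with a finite loss of derivatives.

Our bumps will be supported in $\cQ_0=\{-1\le x\le0,\ |u|,|v|\le4\}$. For $|t|\le10$, the causal future and past of $\cQ_0$ lie in the box $\cQ=\{-20\le x\le0,\ |t|\le10,\ |u-v|\le20\}$. Fix a large absolute constant $R$. For $f$ holomorphic on the bidisc $\{|u|,|v|<R\}$, with finite supremum norm $\|f\|$, define the \emph{incident field}
$$I[f]=\Big(\frac2\kappa\sum_{k\ge0}\frac{x^{2k+1}}{(2k+1)!}(2\p_u\p_v)^kf_{uv},\ \ f\p_x\Big).$$
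It solves $\cP_0I[f]=0$, and it is holomorphic and $O(\|f\|)$ on a fixed complex neighborhood of $\cQ$. By Holmgren's theorem for $\Box$, any solution of $\cP_0U=0$ over the real square $|u|,|v|<R$ with $X=f\p_x$ equals $I[f]$ on $\cQ$.

\begin{lemma}\label{far}
Let $W$ be the retarded solution of $\cP_0W=D$, with $D$ supported in $\cQ_0$. On $\{u,v>2R\}$ its displacement is $f\p_x$, where
$$f(y)=c_n\big\la D,I[E(y-\cdot)]\big\ra+(\text{an affine function}),\qquad E(u,v)=\sqrt{uv},\quad c_n\ne0 .$$
\end{lemma}

\begin{proof}
By \eqref{plane}, $Y=0$ in this region. Put $\mathcal D\sigma=\p_u^2\sigma_{vv}+\p_v^2\sigma_{uu}-2\p_u\p_v\sigma_{uv}$. For data $(0,\sigma,0)$, \eqref{plane} gives $\p_u\p_v\phi=-\frac14\mathcal D\sigma$ on the boundary, and the Laplace transform gives $\p_x\phi=(2\p_u\p_v)^{1/2}\phi$ there. So the retarded $f$ is a nonzero multiple of $(\p_u\p_v)^{-3/2}\mathcal D\sigma$, that is, of $\sqrt{u_+v_+}*\mathcal D\sigma$.

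Let $U^*$ be the advanced solution with data $(0,\sigma^*,0)$, where $\sigma^*$ has compact support in $\{u,v>2R\}$. By reflection, $U^*=-c_n\int I[E(y-\cdot)]\,\mathcal D\sigma^*(y)\,dy$ on $\cQ$, with $c_n\ne0$. By Lemma \ref{green}(a), $\la D,U^*\ra=\int\sigma^*\cdot\pi'_X=-\int f\,\mathcal D\sigma^*\,dy$. As $\sigma^*$ is arbitrary, the two sides of the asserted formula have the same Hessian.
\end{proof}

The first term in Lemma \ref{far} is holomorphic for $\operatorname{Re}u,\operatorname{Re}v>2R$, so it can serve as the incident field for a later bump. For a large integer $j$ put
\be\label{params}
a=\exp(-j^{5/6}),\qquad G=\exp(j^{6/7}),\qquad\Lambda=a^{-2}G^3 .
\ee
These will be the curvature of the bump, the logarithm of its gain up to a constant factor, and the frequency at which it operates. The main result of this section is the following.

\begin{proposition}\label{bump}
Fix $K_0$, and let $f$ be real on real points, with $|f_{uu}(0)|=1$ and $\|f\|\le K_0$. For large $j$ there are a function $\psi=\psi_0+\psi_1+\psi_2$ supported in $\{|u|,|v|\le4\}$ and a real field $W$ on $\{t\le10\}$, supported in $\cQ\cap\{u,v\ge-4\}$, such that $\cP_\psi(I[f]+W)=0$ and the following hold.

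{\rm(a)} $\psi_0$ is $a$ times a fixed $\cG^{3/2}$ function, and $|\p^\alpha\psi_i|\le e^{-cG}\big(Ca^{-2}G(|\alpha|+G)^2\big)^{|\alpha|}$ for $i=1,2$.

{\rm(b)} $\|W\|_{C^k}\le C_ke^{CG}$ for every $k$, with $C$ independent of $k$.

{\rm(c)} There are a point $y_0\in[-3,3]^2$ and a real homogeneous second order operator $\sQ$ with constant coefficients, with $|\sQ|\ge e^{cG}$, such that for all $f^*$
$$\big\la\cP_0W,I[f^*]\big\ra=(\sQ f^*)(y_0)+o(1)\,|\sQ|\,\|f^*\|\qquad(j\to\infty).$$
The constants $c,C,C_k>0$ and the term $o(1)$ are uniform in $f$ and $f^*$.
\end{proposition}

Note that $\cP_0W$ is supported in $\cQ_0$. By (c) and Lemma \ref{far}, the bump acts on its timelike future as a very strong point quadrupole. We take
$$\psi_0=-\tfrac12au^2\chi_1(u,v),$$
where $\chi_1\in\cG^{3/2}$ is supported in $[-4,4]^2$ and equals $1$ on $[-3,3]^2$.

\subsection{Upper bounds}

In the rest of \S5, all functions depend on $j$, $f$ and $f^*$, with $\|f^*\|\le1$, and all bounds are uniform in these. Call a function $F$ on a box \emph{moderate} if for some $C$
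$$|\p^\alpha F|\le e^{CG}\big(Ca^{-2}G(|\alpha|+G)^2\big)^{|\alpha|}\qquad\text{for all }\alpha .$$
This property is preserved by sums, products, differentiation and integration in $t$. For numbers $\sM\ge e^{-CG}$, write $F\preceq\sM$ if $\sup|F|\le e^{o(G)}\sM$. Every fixed power of $\Lambda$ is $\preceq1$.

Let $\|\cdot\|_{(\varrho)}$ be the norm $\|\cdot\|_{L,p}$ with the factors $e^{-\lambda kt}$ omitted, for
\be\label{choice}
s=2,\qquad m=\varrho G,\qquad L=c_1a^{-2}m,
\ee
where $c_1>0$ is a constant fixed below.

\begin{lemma}\label{interp}
Let $F$ be moderate on a box with sides $\ge1$, and let $F\preceq\sM$. Then $\p^\alpha F\preceq\sM$ for each fixed $\alpha$. Moreover, for each $\epsilon'>0$ and each sufficiently large $\varrho$, we have $\|F\|_{(\varrho)}\le e^{\epsilon'G}\sM$ for large $j$.
\end{lemma}

\begin{proof}
We may take $\sM=1$. Let $N=\lceil G\rceil$. Derivatives of order $k\ge N$ are bounded by $(Ca^{-2}G)^kk!^2$, while $M_k\ge L^kk!^2$. So these orders contribute $O(1)$ to the norm when $\varrho$ is large.

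Derivatives of order $N$ are bounded by $(C\Lambda)^N$. On a cube of side $r=cN/\Lambda$, with $c$ small, $F$ therefore differs from its Taylor polynomial of degree $N-1$ by a function whose derivatives of order $k<N$ are at most $(N/r)^k$. Markov's inequality states that a polynomial $\mathsf p$ of degree at most $N$ satisfies $\sup|\mathsf p^{(k)}|\le(N^{2k}/k!)\sup|\mathsf p|$ on $[-1,1]$. Applying it in each variable, we obtain
$$|\p^\alpha F|\le e^{o(G)}(CG\Lambda)^k/k!\qquad(|\alpha|=k<N).$$
This proves the first assertion. Since $M_k\ge k!(Lm)^k=k!(c_1\varrho^2\Lambda/G)^k$, these orders contribute at most $e^{o(G)}\sum_k(CG/\varrho)^{2k}/k!^2\le e^{o(G)+2CG/\varrho}$ to the norm.
\end{proof}

\begin{lemma}\label{upper}
{\rm(a)} There are solutions $U_0,U_0^*$ of $\cP_{\psi_0}U=0$ on $\cQ$ such that $U_0-I[f]$ is supported in $\{u,v\ge-4\}$ and $U_0^*-I[f^*]$ is supported in $\{u,v\le4\}$. Both differences are $O(a)$ in a fixed $\cG^2$ norm.

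{\rm(b)} Let $\psi-\psi_0$ be moderate, supported in $[-4,4]^2$ and $\preceq e^{-cG}$ for some $c>0$. Let $D$ be moderate and supported in $\cQ_0\cap\{u\ge u_0,\ v\ge v_0\}$. Then $\cP_\psi W=D$ has a moderate solution on $\{t\le10\}$, supported in $\cQ\cap\{u\ge u_0,\ v\ge v_0\}$. If $D\preceq\sM$, then $W\preceq\sM$ on any region $t\le u_0+v_0+o(1)$.
\end{lemma}

\begin{proof}
To solve $\cP_\psi W=D$, first remove $F$ by solving a scalar Dirichlet problem. Next solve $\Ric'_h=0$, $\beta h=0$ with the boundary data determined by the remaining $(\sigma,\ell)$, as in \S\ref{linsol}. Nothing depends on $z$, so both steps are applications of Proposition \ref{model} in three variables. Finally average $h$ over $O(n-2)$ and recover $(\phi,X)$ from \eqref{hdef}. The support statements hold because $u$ and $v$ do not decrease along future causal curves. It remains to choose the parameters. We take $\lambda=1/20$ and $T\le20$.

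For (a), take $s=2$, $m=20$ and $L$ large and fixed. By \S\ref{bdry}, \eqref{Hg} and \eqref{Hc} hold with a fixed $K$, and \eqref{cond} holds once $a$ is small. The source $(\cP_0-\cP_{\psi_0})I[f]$ is $O(a)$, so \eqref{main} gives the claim for $U_0$. For $U_0^*$, reverse time.

For (b), use \eqref{choice}. By Lemma \ref{interp}, for $\varrho$ large each fixed derivative of $\psi-\psi_0$ has norm at most $e^{-cG/2}\le a$. So for large $j$, \eqref{Hg} and \eqref{Hc} hold with $K$ independent of $\varrho$ and $c_1$. Fix $c_1=\e\lambda^3$, with $\e=\e(K)$. Then \eqref{cond} holds, since $a^2\Lambda_k=c_1m(k+1)(k+m)\le\e\gamma_k^3$. As $M_k\le(L(k+m)^2)^k$, \eqref{main} shows that the solution is moderate. Now start at time $u_0+v_0$ and take $T=o(1)$. The factor $(Lm)^pe^{\lambda mT}$ in \eqref{main} is then $e^{o(G)}$ for each fixed $\varrho$. Lemma \ref{interp}, with $\epsilon'$ arbitrary, shows that each step preserves the bound $\preceq\sM$.
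\end{proof}

\subsection{The unstable mode}

For $n=3$, equation \eqref{airy} below is the one found for the round cylinder in \cite{LSW,LRSW}, where a nonreal root was computed numerically.

\begin{lemma}\label{mode}
There are a constant $c_0>0$ and a complex solution $U^\sharp$ of $\cP_{\psi_0}U^\sharp=0$ on $\cQ\cap\{|u|,|v|\le3\}$ with the following properties. Each fixed derivative of $U^\sharp$ is bounded by $e^{-c_0Gt+o(G)}$. On the boundary,
$$B^\sharp=\mathsf e\,(dv^2+o(1)),\qquad J^\sharp=O(a)|\mathsf e|,$$
where $\mathsf e$ is a function such that $|\mathsf e|=e^{-c_0Gt+o(G)}$ and $1/\mathsf e$ is moderate.
\end{lemma}

\begin{proof}
We first show that
\be\label{airy}
\Ai'(z)=\tfrac2\kappa z^2\Ai(z)
\ee
has a nonreal root. The difference $\mathsf d$ of the two sides is a real entire function of order at most $3/2$, and $\mathsf d(0)\ne0$. If all its zeros $z_i$ were real, Hadamard's factorization would give $(\log\mathsf d)''(0)=-\sum z_i^{-2}\le0$. But $\mathsf d'(0)=0$ and $\mathsf d''(0)/\mathsf d(0)=(1-4/\kappa)\Ai(0)/\Ai'(0)>0$. So there is a root $z_0$ with $\operatorname{Im}z_0<0$. The zeros of $\Ai$ are real, so $\Ai(z_0)\ne0$. Put $c_0=2^{-1/3}|\operatorname{Im}z_0|$.

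On $\bR^{1,2}$ use the coordinates $u$, $\tilde x=x+\frac12au^2$ and $\tilde v=v+au\tilde x-\frac16a^2u^3$. The domain becomes $\tilde x\le0$, and
$$\eta=-2\,du\,d\tilde v+d\tilde x^2+2a\tilde x\,du^2,\qquad\Box=-2\p_u\p_{\tilde v}-2a\tilde x\p_{\tilde v}^2+\p_{\tilde x}^2,\qquad A=a\,du^2,\qquad H=0 .$$
Put $\rho=i\Lambda-c_0G$, let $\vartheta$ be the cube root of $-2a\rho^2$ close to the positive axis, and put $\zeta=\vartheta^2z_0/(2\rho)$. Then $\zeta=-i2^{-1/3}z_0G(1+o(1))$, so $\operatorname{Re}\zeta=-c_0G+o(G)$. With $\mathsf e=\exp(\zeta u+\rho\tilde v)$, define $U^\sharp=(\phi,Y+f^\sharp\nu)$ by
$$f^\sharp=-\frac{\mathsf e}{\rho^2},\qquad Y^\flat=-\frac{af^\sharp}\zeta\,du,\qquad\phi=\frac{a\rho f^\sharp}{2\zeta}\,\frac{\Ai(z_0-\vartheta\tilde x)}{\Ai(z_0)} .$$
Airy's equation gives $\Box\phi=0$, and $q'_X=2\delta^*Y+2f^\sharp A=2\phi q$. The last equation of the system reads $2\zeta\rho f^\sharp=\kappa\p_{\tilde x}\phi$. Since $\zeta^2=-\frac12a\vartheta z_0^2$, this is \eqref{airy}. Finally, $B^\sharp=-f^\sharp(\zeta\,du+\rho\,d\tilde v)^2$.

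The stated bounds follow because $\tilde v=v+O(a)$, and because $\Ai$ and its derivatives are bounded on the ray $z_0+\vartheta\bR_+$, uniformly in $j$. Cauchy's estimate on polydiscs of radius $\min(1,(|\alpha|+G)/\Lambda)$ shows that $1/\mathsf e$ is moderate.
\end{proof}

\subsection{Construction of the bump}

\begin{proof}[Proof of Proposition \ref{bump}]
Put $\theta=1/j$ and $\epsilon=e^{-c_0G/4}$. Let $\chi_\theta(y)=\chi_2(y/\theta)$, where $\chi_2\ge0$ is a $\cG^2$ cutoff supported in $[-1,1]^2$ with $\chi_2(0)=1$.

\smallskip
\emph{Step 1: exciting the mode.} The displacement of $U_0$ has $|B_{uu}|=1+o(1)$ on $\supp\chi_\theta$, and $J=O(a)$. By Lemmas \ref{green}(b) and \ref{mode}, $\cB(U_0,U^\sharp)=\mathsf e\,(\pm2+o(1))$ there. So one of the two choices $\psi_1=\epsilon\chi_\theta\operatorname{Re}(1/\mathsf e)$ and $\psi_1=\epsilon\chi_\theta\operatorname{Im}(1/\mathsf e)$ satisfies
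$$\Big|\int\psi_1\,\cB(U_0,U^\sharp)\,dy\Big|\ge c\,\epsilon\theta^2 .$$
This $\psi_1$ is moderate and $\preceq\epsilon$. Lemma \ref{upper}(b) gives a moderate solution $U_1=U_0+W_1$ of $\cP_{\psi_0+\psi_1}U_1=0$, where $W_1$ is supported in $\{u,v\ge-\theta\}$ and $W_1\preceq\epsilon$ for $t\le10\theta$. Consequently $\cP_{\psi_0}W_1=(\cP_{\psi_0}-\cP_{\psi_0+\psi_1})U_1$ equals $-\dot\cP U_0$, with $\dot\psi=\psi_1$, up to an error $\preceq\epsilon^2$. Therefore $|\la\cP_{\psi_0}W_1,U^\sharp\ra|\ge\frac c2\epsilon\theta^2$.

Let $\chi(t)$ be a cutoff equal to $1$ for $t\le1$ and to $0$ for $t\ge3/2$. The field $\chi W_1$ has compact support in $\{|u|,|v|<3\}$, so $\la\cP_{\psi_0}(\chi W_1),U^\sharp\ra=0$ by Lemma \ref{green}(a). The commutator $[\cP_{\psi_0},\chi]$ is supported in $\{t\ge1\}$, where $U^\sharp$ and its derivatives are $\preceq\epsilon^4$. Hence
\be\label{growth}
\|W_1\|_{C^1(t\le3/2)}\ge e^{-o(G)}\epsilon^{-3}.
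\ee

\smallskip
\emph{Step 2: the growth is visible in $B$.} Let $\phi,X,B,J$ now belong to $U_1$, and let $B_\tau$ be the supremum of $|B|$ over the points of $\cQ$ with $x=0$ and $t\le\tau$. For $0\le\tau\le2$ we have $B_\tau\ge\frac12$, and we claim that
\be\label{obs}
J\le CaB_\tau\qquad\text{and}\qquad U_1\preceq B_\tau\qquad\text{on }\{t\le\tau\}.
\ee
Linearizing the Gauss equation $R_q=H^2-\la A,A\ra$, with $q'_X=2\phi q$ and $A=O(a)$, gives $|\Box_q\phi|\le Ca(|B|+|\phi|)$. The boundary is two-dimensional, and $\phi$ vanishes on it outside $\{u,v\ge-4\}$. Integration along the two families of null curves and Gronwall's inequality give the first bound in \eqref{obs}.

By Lemma \ref{interp}, each fixed tangential derivative of $\phi$ on the boundary is then $\preceq B_\tau$. The usual $C^k$ estimates for the Dirichlet problem, applied to the difference of $\phi$ and its incident part, give $\phi\preceq B_\tau$ in the bulk. The embedding $\mathbf r$ of the boundary satisfies $\p_a\p_b\mathbf r=\Gamma_{ab}^c\p_c\mathbf r-A_{ab}\nu$. Linearizing this gives $|\p^2X|\le C(|\p X|+|B|+J)$, so $|X|\le CB_\tau$ by Gronwall's inequality. This proves \eqref{obs}.

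By \eqref{growth}, \eqref{obs} and Lemma \ref{interp}, $B_{3/2}\ge e^{-o(G)}\epsilon^{-3}$. On the other hand $B_2\le e^{CG}$. By the pigeonhole principle there is $\tau\in[\frac32,2-\theta]$ with $B_{\tau+\theta}\le e^{C\theta G}B_\tau$. Let $\chi_*(t)$ be a nonincreasing rescaled $\cG^2$ cutoff, equal to $1$ for $t\le\tau$ and to $0$ for $t\ge\tau+\theta$. Let $\chi_*|B|$ attain its maximum $\sM$ at $y_0$. Then
\be\label{peak}
\sM\ge B_\tau\ge e^{-o(G)}\epsilon^{-3},\qquad U_1\preceq\sM\ \text{ on }\{t\le\tau+\theta\},\qquad J(y_0)\le Ca|B(y_0)| .
\ee
The last bound holds because the monotonicity of $\chi_*$ gives $B_{t(y_0)}=|B(y_0)|$. Since $B\preceq1$ for $t\le10\theta$ and outside $\{u,v\ge-\theta\}$, we have $t(y_0)>10\theta$ and $y_0\in[-\theta,2+\theta]^2$.

\smallskip
\emph{Step 3: returning to low frequency.} Let $\mathsf k$ be a real Schwartz function on $\bR^2$ whose Fourier transform has compact support and equals $1$ on the unit disc. With $\Lambda'=C_2\Lambda$, put
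$$\psi_2(y)=\epsilon\,\chi_*(t)\,\chi_\theta(y-y_0)\,\Lambda'^2\,\mathsf k(\Lambda'(y-y_0)).$$
The function $\chi_*\chi_\theta(\cdot-y_0)\cB(U_1,U_0^*)$ is moderate and compactly supported. So its Fourier transform at a frequency $\xi$ is at most $(C\Lambda/|\xi|)^{\lceil G\rceil}$. Hence for a large constant $C_2$, independent of $f^*$,
\be\label{delta}
\int\psi_2\,\cB(U_1,U_0^*)\,dy=\epsilon\,(\chi_*\cB(U_1,U_0^*))(y_0)+O(1).
\ee
The function $\psi_2$ is moderate and $\preceq\epsilon$, and its support is later than that of $\psi_1$. Let $\psi=\psi_0+\psi_1+\psi_2$. By \eqref{peak} and Lemma \ref{upper}(b), there is a moderate solution $U=U_1+W_2$ of $\cP_\psi U=0$, where $W_2$ vanishes over $\supp\psi_1$ and $W_2\preceq\epsilon\sM$ for $t\le t(y_0)+2\theta$. Put $W=U-I[f]$. Then (a) follows from Lemma \ref{interp}, and (b) holds since $W$ is moderate.

For (c), we have $\la\cP_0(U_0-I[f]),I[f^*]\ra=O(1)$, and
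$$\big\la\cP_0(U-U_0),I[f^*]\big\ra=\big\la\cP_{\psi_0}(U-U_0),U_0^*\big\ra,$$
where the pairings are those of $\psi=0$ and $\psi=\psi_0$ respectively. Indeed, cut off $U-U_0$ between $t=9$ and $t=10$ and apply Lemma \ref{green}(a) to each side. Both sides become the same commutator term, because $\psi_0=0$ and $U_0^*=I[f^*]$ there.

Now $\cP_{\psi_0}(U-U_0)=(\cP_{\psi_0}-\cP_\psi)U$. Over $\supp\psi_1$ this is $\preceq\epsilon$. Over $\supp\psi_2$ it equals $-\dot\cP U_1$, with $\dot\psi=\psi_2$, up to an error $\preceq\epsilon^2\sM$. Also $J^*=O(a)$ and $B^*=-\p_y^2f^*+O(a)$ for the field $U_0^*$. By Lemma \ref{green}(b), \eqref{peak} and \eqref{delta},
$$\big\la\cP_0W,I[f^*]\big\ra=\epsilon\sM\Big(\cB_0\Big(\frac{B(y_0)}{|B(y_0)|},\,\p_y^2f^*(y_0)\Big)+o(1)\Big).$$
Since $\cB_0$ is uniformly nondegenerate and $\epsilon\sM\ge\epsilon^{-1}$, this is (c).
\end{proof}

\section{Completion of the Counterexample}

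\begin{proof}[Proof of Theorem \ref{ThmII}]
Write $a_j,G_j$ for the numbers in \eqref{params}, and put $\delta_j=j^{-6/5}$. The equation $\cP_\psi U=0$ is invariant under translations, and under dilations if $\psi$ and $X$ are scaled as lengths. Fix a large $j_0$. For each $j_1>j_0$ we place bumps of size $\delta_j$ at points $P_j$ of the plane $x=0$, in the order $j=j_1,j_1-1,\dots,j_0+1$ of increasing time. Then we let $j_1\to\infty$.

\smallskip
\emph{A finite chain.} Start with $P_{j_1}=0$ and the solution $\phi=0$, $X=(u^2/2\delta_{j_1})\p_x$ of $\cP_0U=0$. The induction hypothesis at stage $j$ is as follows. In coordinates centered at $P_j$ and rescaled by $\delta_j$, the field constructed so far equals $I[f_j]+(0,l_j\p_x)$ on $\cQ$, where $l_j$ is affine and
\be\label{ind}
\|f_j\|\le K_0\,\varsigma_j,\qquad\varsigma_j:=|\p_u^2f_j(0)|>0 .
\ee
Here $K_0\ge R^2$ is an absolute constant, chosen below.

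Apply Proposition \ref{bump} to $f_j/\varsigma_j$, obtaining $\psi,W,\sQ,y_0$. Add $\varsigma_jW$ to the field, continued to all later times by \eqref{plane}. The displacement $l_j\p_x$ is the restriction to the plane of a Killing field of $\eta$. We replace it by the restriction of that Killing field to the new boundary, which is an exact solution and differs from $l_j\p_x$ only on the bump. The earlier bumps lie at earlier times and are unaffected. So we again have an exact solution.

By Lemma \ref{far} and Proposition \ref{bump}(c), the displacement of $W$ for $u,v>2R$ is, up to an affine function,
\be\label{out}
c_n(\sQ E)(y-y_0)+o(1)\,|\sQ|\,|y| .
\ee
The same bound holds for its holomorphic extension. The functions $\p_u^4E$, $\p_u^3\p_vE$ and $\p_u^2\p_v^2E$ are nonzero multiples of $(uv)^{-3/2}(v/u)^k$, with $k=2,1,0$. A nonzero quadratic polynomial cannot vanish at three points. So at one of the points $y_*=(10R,10kR)$, $k=1,2,3$, we have $|\p_u^2\sQ E(y_*)|\ge c|\sQ|$, with $c$ absolute. Put $P_{j-1}=P_j+\delta_j(y_0+y_*)$.

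For large $j$, the contribution \eqref{out} to $f_{j-1}$ satisfies an inequality of the form \eqref{ind} with an absolute constant. We take $K_0$ at least twice this constant, and then choose $j_0$. The contribution has $|\p_u^2(\cdot)(0)|$ comparable to $|\sQ|\varsigma_j\ge e^{cG_j}\varsigma_j$. By \eqref{out}, an earlier bump $i>j$ contributes at most $C\delta_i^{-2}\varsigma_{i-1}$ to $\|f_{j-1}\|$. The starting solution contributes at most $C\delta_{j_1}^{-2}\varsigma_{j_1}$. By induction the sum of these is $o(|\sQ|\varsigma_j)$. Hence \eqref{ind} holds at stage $j-1$, and, after decreasing $c$,
\be\label{gain}
\varsigma_{j-1}\ge e^{cG_j}\varsigma_j .
\ee
Since $\sum\delta_j<\infty$, all the bumps lie in a small neighborhood of the origin if $j_0$ is large.

\smallskip
\emph{The limit.} Divide the solution by $\varsigma_{j_0}$, so that now $\varsigma_{j_0}=1$. Since $G_{j+1}/G_j\to1$, we have $G_j^{-1}\sum_{j_0<i\le j}G_i\to\infty$. So \eqref{gain} gives
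$$\varsigma_j\le C_Ne^{-NG_j}\qquad\text{for every }N,$$
uniformly in $j_1$. By Proposition \ref{bump}(b) and the estimates for \eqref{plane}, the field added at stage $j$ is $O(e^{-G_j})$ in each $C^k$ norm on bounded sets. The same then holds for $l_j$ and the Killing correction. The starting solution tends to zero as $j_1\to\infty$. Thus the solutions are bounded in $C^\infty$.

The boundary functions are bounded in $\cG^s$ for each $s>3$. As the bumps are disjoint, it is enough to check this for one bump. After rescaling, the derivatives of order $k$ of $\psi_0$ are at most
$$Ca_j(C/\delta_j)^kk!^{3/2}\le Ca_j\exp(C\delta_j^{-2/3})\,k!^3=C\exp(Cj^{4/5}-j^{5/6})\,k!^3 .$$
Next fix $3<s'<s$. Since $a_j$ and $\delta_j$ are $G_j^{-o(1)}$, Proposition \ref{bump}(a) bounds the rescaled derivatives of $\psi_1$ and $\psi_2$ by
$$e^{-cG_j}C^k(k+G_j)^{s'k}\le C'^k\exp\big(sG_j^{s'/s}-cG_j\big)\,k!^s .$$
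Both exponential factors are bounded in $j$.

By the Arzel\`a--Ascoli theorem, a subsequence converges as $j_1\to\infty$. The limit consists of a compactly supported $\psi\in\bigcap_{s>3}\cG^s$, small in $C^1$, and a smooth solution $U$ of $\cP_\psi U=0$. This solution vanishes for $t\le0$, and for $t\le\frac12$ it is supported in $\{|x|,|u-v|\le1\}$. Near the limit of the points $P_{j_0}$ the boundary is plane, and at that point $|B_{uu}|=1/\delta_{j_0}$.

Define $h$ by \eqref{hdef}, extending $X$ as $\chi_0(x)X$. Then $\Ric'_h=0$, $\mathsf b'_h=0$, and $h=0$ for $t\le0$. At the point just described, the variation of the second fundamental form has $uu$ component $B_{uu}\ne0$. So $h$ is not of the form $\delta^*X'$ with $X'$ vanishing on the boundary.

\smallskip
\emph{The compact example.} Let $(M,g)$ be the flat spacetime
$$-10-\psi(-u,-v)\le x\le\psi(u,v),\qquad|t|\le\tfrac12,$$
with $u-v$ and $z$ periodic of period $10$. After straightening the two boundary components as in \S5 and shifting $t$, this is a metric of class $\bigcap_{s>3}\cG^s$ on $[0,1]\times S$. The tensor $h$ vanishes near $S$ and near the left boundary component. By \S2.1, we can add a gauge term to achieve $\beta h=0$ without changing $h$ near $S$. Then $h$ is a kernel element with the stated properties.

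The map $(u,v,x)\mapsto(-u,-v,-10-x)$ is an isometry of $M$. It carries $h$ to a nonzero solution $k$ of $\Ric'_k=0$, $\beta k=0$, $\mathsf b'_k=0$ that vanishes near the final slice. Choose $F$, smooth with compact support in the interior of $M$, such that $\int\la F,\bar k\ra\ne0$. By \S2.1 and Lemma \ref{dual}, the datum $(F,0,0,0)\in T(\cT^H)$ is not in the closure of the range of $D\Phi^H_g$.
\end{proof}

\end{document}
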